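\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{float}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newenvironment{proofof}[1]{\smallskip\noindent{\bf Proof of #1.}}{\hspace*{\fill}$\Box$\par}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Maj}{\mathsf{Maj}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}

\floatstyle{boxed}
\newfloat{Problem}{H}{pro}
\newfloat{Procedure}{H}{prc}

\title{Beyond the Four Russians: Super-Polylogarithmic Savings for\\
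Online Matrix--Vector Multiplication and the Multiphase Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that table lookup can speed up matrix--vector multiplication by more than any power of $\log n$, over $\F_2$ and over the integers.

Fix $\eps>0$. Every $n\times n$ matrix $A$ with $O(\log n)$-bit entries can be preprocessed in time $O(n^{2+\eps})$ so that the product of $A$ with any vector of $O(\log n)$-bit entries takes time
\[
n^2/2^{\Omega(\sqrt{\log n})}.
\]
The algorithm is deterministic, runs on the word RAM, and its time bound holds in the worst case. Over $\F_2$ the previous bound was $O(n^2/\log^2 n)$ \cite{Wil07}, and we know of no super-polylogarithmic saving with polynomial space even in the cell-probe model. Larsen and Williams \cite{LW17} obtained a saving of the same order as ours, with randomization and amortization, by an argument specific to the Boolean semiring.

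The result has the following consequences.
\begin{itemize}
\item The Multiphase Problem for Inner Product, for which super-logarithmic lower bounds were recently proved \cite{Ko25,Ko26a}, has a data structure with $t_u t_q\le mn/2^{\Omega(\sqrt{\log m})}$ when the number $m$ of sets and their length $n$ are polynomially related.
\item For every constant $C$ and every word size $4\log n\le w\le n^{\alpha}$, where $\alpha=\alpha(C)>0$, matrix--vector multiplication over $\F_2$ takes $O(n^2/w^C)$ cell probes.
\item The determinant and inverse of a matrix over a prime field of polynomial size can be maintained under rank-one updates in amortized time $n^2/2^{\Omega(\sqrt{\log n})}$.
\end{itemize}

The method of the Four Russians addresses a table by a block of the input vector. We address it by a sketch that is exponentially shorter than the block. The lookups are then contaminated by interference, and we force all of it into a fixed half of the Fourier coefficients. These results neither prove nor refute the Multiphase Conjecture.
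\end{abstract}

\newpage

\section{Introduction}

\Patrascu's Multiphase Problem \cite{Pat10} asks for a data structure that supports three kinds of operations.
\begin{itemize}
\item Vectors $S_1,\ldots,S_m\in\{0,1\}^n$ are preprocessed and stored in memory.
\item A vector $T\in\{0,1\}^n$ changes one coordinate at a time, at cost $t_u$ per change.
\item On query $q\in[m]$, the value $f(S_q,T)$ is reported at cost $t_q$.
\end{itemize}
Cost is running time on the word RAM, or the number of memory accesses in the cell-probe model \cite{Yao81}. \Patrascu{} conjectured that $\max\{t_u,t_q\}$ is polynomial in $n$ when $f$ is Disjointness and $m$ is a suitable polynomial in $n$. He showed that this would give polynomial lower bounds for many dynamic problems.

The first super-logarithmic lower bounds for the problem were proved for Inner Product modulo $2$ \cite{Ko25,Ko26a}. In that case the task is to maintain the product of a fixed matrix with a changing vector. The obvious solution recomputes the product after every $B$ updates and lets a query correct for the recent ones. This gives $t_ut_q=O(mn)$. Packing bits into words and tabulating small products saves a few logarithmic factors. For an arbitrary matrix over $\F_2$, as far as we know, nothing saved more. It is therefore natural to guess that the lower bounds should eventually be pushed all the way to $mn/\polylog(n)$.

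We show that this guess is wrong.

\subsection{Our Result}

The core of the matter is the following static problem.

\begin{Problem}
\begin{itemize}
\item An $m\times n$ matrix $A$ is preprocessed.
\item Given a vector $x$ of length $n$, output $Ax$. Each vector must be answered before the next one arrives.
\end{itemize}
\caption{Online Matrix--Vector Multiplication \label{prob:omv}}
\end{Problem}

\begin{theorem}[Informal; see Theorem \ref{thm:main}]\label{thm:informal}
For integer matrices and vectors with $O(\log m)$-bit entries, and $n\le\poly(m)$, Problem \ref{prob:omv} has a deterministic word-RAM solution with preprocessing time $O(m^{1+\eps}n)$ and worst-case query time
\[
\left\lceil \frac{n}{2^{\Omega(\sqrt{\log m})}}\right\rceil\cdot m\cdot\polylog(m).
\]
\end{theorem}

For square matrices this is $n^2/2^{\Omega(\sqrt{\log n})}$. For matrices with at most $2^{c\sqrt{\log m}}$ columns, where $c>0$ is a small constant, it is within a polylogarithmic factor of the time needed to write down the answer. Reducing the integer product gives the same bounds over $\F_2$, over $\Z_p$ for every $p\le\poly(m)$, and over the Boolean semiring.

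The theorem applies to the composed functions studied in \cite{Ko25} whenever the outer function is symmetric and the gadget is not too long.

\begin{Problem}
\begin{itemize}
\item A gadget $\phi:\{0,1\}^a\times\{0,1\}^a\to\{0,1\}$ and a symmetric function $\psi$ on $n/a$ bits are given as tables. The vectors $S_1,\ldots,S_m\in\{0,1\}^n$, each cut into $n/a$ blocks of length $a$, are preprocessed.
\item The vector $T$ starts at $0^n$. An update overwrites one of its blocks.
\item Query $q\in[m]$ asks for $\psi\big(\phi(S_q[1],T[1]),\ldots,\phi(S_q[n/a],T[n/a])\big)$.
\end{itemize}
\caption{Multiphase Problem with a Symmetric Outer Function \label{prob:mp}}
\end{Problem}

\begin{theorem}[Informal; see Theorem \ref{thm:multiphase}]
Let $m$ and $n$ be polynomially related and let $a\le c\sqrt{\log m}$ for a small constant $c>0$. Problem \ref{prob:mp} has deterministic worst-case data structures with $t_ut_q\le mn/2^{\Omega(\sqrt{\log m})}$. For $m=n$, both $t_u$ and $t_q$ can be made $n/2^{\Omega(\sqrt{\log n})}$.
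\end{theorem}

Inner Product and Disjointness are the cases $a=1$, $\phi=\mathsf{AND}$. Section \ref{sec:applications} also shows that the saving beats every fixed power of the word size, and applies it to dynamic linear algebra and to nearest neighbor search.

\paragraph{What is not proved} Our savings on the word RAM are $n^{o(1)}$. They are consistent with the Multiphase Conjecture and with the Online Matrix--Vector conjecture of \cite{HKNS15}, and we prove no new lower bound. For $m=n^{1+\Omega(1)}$ our data structure does not give $\max\{t_u,t_q\}=o(n)$. The constants in the exponents are tiny, so the algorithms are of theoretical interest only.

\subsubsection{Comparison with Previous Results}

The method of the Four Russians \cite{ADKF70} gives query time $O(n^2/\log n)$ for square matrices over a fixed finite ring. Williams \cite{Wil07} obtained $O(n^2/(\eps\log n)^2)$ after $O(n^{2+\eps})$ preprocessing, over any fixed finite semiring. Fast matrix multiplication gives polynomial savings when many vectors are available at once, but the vectors in Problem \ref{prob:omv} arrive one at a time.

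More is known over the Boolean semiring. Larsen and Williams \cite{LW17} gave a randomized algorithm with amortized time $n^2/2^{\Omega(\sqrt{\log n})}$, and a cell-probe data structure with $O(n^{7/4}/\sqrt w)$ probes. Chakraborty, Kamma and Larsen \cite{CKL18} lowered the number of probes to $\tilde O(n^{3/2})$. These methods use the fact that one nonzero term settles a Boolean sum, so that the hard queries expose large all-zero submatrices that can be remembered. A sum modulo $2$ has no such property. In the Boolean case Theorem \ref{thm:informal} matches the order of the saving in \cite{LW17}. It is deterministic and worst-case, at the price of a preprocessing stage.

Our bound does not conflict with the known lower bounds. Most matrices over $\F_2$ need Boolean circuits of size $\Omega(n^2/\log n)$, by counting, but a circuit cannot look up an address that depends on its input at unit cost. The bounds over $\F_2$ in \cite{CKL18} concern systematic data structures with little redundancy, and those of \cite{CGL15} are nearly quadratic only over very large fields.

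\paragraph{Multiphase Program} Ko \cite{Ko25} proved $\max\{t_u,t_q\}=\tilde\Omega(\log^{3/2}n)$ for a class of functions that contains Inner Product. He then obtained $\Omega((\log n/\log\log n)^2)$ for Inner Product \cite{Ko26a} and for Disjointness \cite{Ko26b}. Polynomial bounds are known under restrictions on adaptivity \cite{KW20}. The theorem of \cite{Ko25} transfers hardness from communication to data structures. Inner Product has linear communication complexity, so our result shows that no transfer theorem of this kind can give $t_ut_q\ge mn/\polylog(n)$.

\subsection{Technical Contribution}

\subsubsection{The method of the Four Russians}

Cut $x$ into blocks of $g$ bits. For each row of $A$ and each block, tabulate the $2^g$ possible inner products. A query then needs one lookup per row and block. The address of the lookup is the block itself, so polynomial space forces $g=O(\log n)$.

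For a single row this cannot be improved. If one lookup must return the inner product for every possible row, and its address depends only on $x$, then the address determines the block. Any further gain has to come from treating many rows together.

\subsubsection{Our technical centerpiece}

We consider a \emph{tile} of $A$ with about $L/2$ rows and $g$ columns, and compute its product with $x\in\{0,1\}^g$ from $L$ lookups. Each lookup is addressed by its own linear sketch of $x$, of only $\polylog(g)$ bits. No single lookup determines an output. The outputs appear after a Fourier transform of the $L$ values.

Work in a small field $\F$ and put $M=|\F|-1$. Index the lookups by points $z\in(\F^*)^u$, and index the rows by exponent vectors $\beta\in\Z_M^u$. Our goal is to evaluate, at every $z$, the polynomial
\[
\sum_{\beta,j}A_{\beta,j}\,x_j\,z^\beta .
\]
Give the columns nearly orthogonal labels $\alpha_1,\ldots,\alpha_g\in\{\pm1\}^{O(\log g)}$. The sketch consists of the sums $H_i(z)=\sum_j x_jz^{i\alpha_j}$ for a constant number of scales $i$. For any one of these scales,
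\[
z^\beta\cdot \frac{H_i(z)}{z^{i\alpha_j}}=x_jz^\beta+\sum_{j'\ne j}x_{j'}z^{\beta+i(\alpha_{j'}-\alpha_j)}.
\]
The left side is a function of $z$ and the sketch, so it can be tabulated. The right side is the term that we want, plus interference. Two ideas dispose of the interference.

\begin{enumerate}
\item \emph{Steering.} By near-orthogonality, all the interfering exponents have about the same inner product with $\alpha_j$, and we can move this common value by choosing $i$. We choose $i$ separately for each matrix entry $(\beta,j)$ so that the value is near $0$ modulo $M$. All the interference from column $j$ then lies in one thin slab of exponents.
\item \emph{Majority.} The slabs of the $g$ columns together cover everything. So we repeat the construction on $r=O(\log g)$ disjoint sets of variables, and combine the $r$ contaminated copies of $x_j$ by the multilinear majority polynomial. Since $x_j$ is $0$ or $1$, a surviving error term must involve more than half of the copies. Its exponent lies in more than $r/2$ slabs at once, and only a $1/(2g)$ fraction of exponents do so.
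\end{enumerate}

A union bound over the columns leaves half of the exponents free of interference. We place the rows of the tile there. This version has $\log L=O(\log^2g\cdot\log\log n)$. Steering in $\Theta(\log\log n)$ blocks at once removes the last factor and makes the sketch only slightly longer. Since $L$ may be a small power of the number of rows, we obtain $g=2^{\Omega(\sqrt{\log m})}$.

\paragraph{Related ideas} Confining unwanted terms to a small common subspace is the principle of interference alignment \cite{CJ08}. Monomials whose exponents have controlled inner products are the basis of matching vector codes and of the retrieval schemes built from them \cite{DGY11,DG16}. Our use of majority parallels the modulus-amplifying polynomials of Toda and of Beigel and Tarui \cite{Tod91,BT94}. The split of monomials by degree is also reminiscent of \cite{BGKL03}. Reducing modulo small primes so that evaluations can be tabulated is due to Kedlaya and Umans \cite{KU11}. We have not seen the steering step, or this combination, in earlier work.

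\section{Preliminary}

Logarithms are to base $2$, and $[g]=\{1,\ldots,g\}$. The word RAM has words of $\Theta(\log m)$ bits and the usual arithmetic operations. In the cell-probe model the query algorithm is given $x$ for free and is charged only for reading cells.

\subsection{Polynomials over a Finite Field}

Let $\F$ be a finite field, $M=|\F|-1$, and $\Z_M=\Z/M\Z$. For $z\in(\F^*)^u$ and $\beta\in\Z_M^u$, the monomial $z^\beta=\prod_v z_v^{\beta_v}$ is well defined, because every $z_v$ satisfies $z_v^M=1$.

\begin{fact}[Fourier Transform]\label{fact:fourier}
Every function $F:(\F^*)^u\to\F$ has a unique expansion $F(z)=\sum_{\beta\in\Z_M^u}\widehat F(\beta)z^\beta$, and $\widehat F(\beta)=M^{-u}\sum_zF(z)z^{-\beta}$. Transforming one variable at a time computes all the coefficients from the values in $O(uM\cdot M^u)$ field operations.
\end{fact}

For odd $r$, the multilinear extension of majority is
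\[
\Maj(y_1,\ldots,y_r)=\sum_{\substack{S\subseteq[r]\\|S|>r/2}}\ \prod_{s\in S}y_s\prod_{s\notin S}(1-y_s).
\]
It can be evaluated in $O(r^2)$ operations: expand $\prod_s(1-y_s+y_sY)$ in powers of $Y$ and add the coefficients of degree more than $r/2$.

\begin{fact}[Majority is Flat at $0$ and $1$]\label{fact:maj}
For each $\xi\in\{0,1\}$ there are integers $c_{\xi,S}$ such that, as polynomials,
\[
\Maj(\xi+E_1,\ldots,\xi+E_r)=\xi+\sum_{|S|>r/2}c_{\xi,S}\prod_{s\in S}E_s .
\]
\end{fact}
\begin{proof}
For $\xi=0$, every summand in the definition is multilinear and is divisible by more than $r/2$ of the variables. For $\xi=1$, note that $\Maj(y)$ and $1-\Maj(1-y_1,\ldots,1-y_r)$ are multilinear and agree on $\{0,1\}^r$, so they are equal. Hence $\Maj(1+E_1,\ldots,1+E_r)=1-\Maj(-E_1,\ldots,-E_r)$, and the first case applies.
\end{proof}

\subsection{Two Standard Estimates}

\begin{fact}[Hoeffding's Inequality]\label{fact:hoeffding}
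If $\alpha\in\{\pm1\}^\kappa$ is fixed and $\alpha'\in\{\pm1\}^\kappa$ is uniform, then $\Pr[\,|\ip{\alpha,\alpha'}|>\eta\kappa\,]\le2\exp(-\eta^2\kappa/2)$.
\end{fact}

\begin{fact}[Consequence of the Prime Number Theorem]\label{fact:primes}
For all sufficiently large $P$, the product of the primes in $(P,2P]$ is at least $2^{P/2}$.
\end{fact}

\section{Proof of Main Theorem}

The precise statement is as follows.

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1]$ and an integer $d\ge1$, and put $c=2^{-17}\sqrt\eps$. Let $n\le m^d$, and let $A$ be an $m\times n$ integer matrix with entries of absolute value at most $m^d$. A deterministic word-RAM algorithm preprocesses $A$ in time and space $O(m^{1+\eps}n)$. Afterwards, for any $x\in\Z^n$ with entries of absolute value at most $m^d$, it computes $Ax$ in worst-case time
\[
\left\lceil\frac{n}{2^{c\sqrt{\log m}}}\right\rceil\cdot m\cdot\log^{O(1)}m .
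\]
\end{theorem}

\paragraph{High Level Proof Strategy}
\begin{enumerate}
\item Section \ref{sec:tile} treats a single tile, over a small field, with a $0/1$ vector. It chooses the column labels, defines the exponents that are free of interference, and proves the identity behind the lookups.
\item Section \ref{sec:assembly} covers $A$ by tiles and sets the parameters. It passes to the integers by Chinese remaindering and by splitting $x$ into bits.
\end{enumerate}

\subsection{Tile Theorem}\label{sec:tile}

\begin{theorem}\label{thm:tile}
Let $r\ge1$ be odd, let $e\ge1$ be an integer, and let $\F$ be a finite field with $M:=|\F|-1\ge2^{33}r$. Put
\[
g=2^{re-1},\qquad t=r\cdot2^{11e},\qquad u=2^{23}r^2e,\qquad L=M^u .
\]
There are a set $K\subseteq\Z_M^u$ with $|K|\ge L/2$, and linear maps $h_z:\F^g\to\F^t$ for $z\in(\F^*)^u$, with the following property. For every matrix $A\in\F^{K\times g}$ there are functions $C_z:\F^t\to\F$ such that, for every $x\in\{0,1\}^g$, the function
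\[
F_x(z):=C_z(h_z(x))
\]
satisfies $\widehat{F_x}(\beta)=(Ax)_\beta$ for all $\beta\in K$.

The set $K$ and a description of the maps $h_z$ can be computed deterministically in $Lg\cdot\poly(u,M)$ operations. After that, one value $h_z(x)$ takes $gt\cdot\poly(u,M)$ operations, and one value of $C_z$ takes $Lg\cdot\poly(u,M)$ operations.
\end{theorem}

We call $h_z(x)$ the \emph{sketch} of $x$ at $z$. A table of $C_z$ has $|\F|^t$ entries, whereas the method of the Four Russians would need $2^g$.

\paragraph{Notation} Put
\[
\eta=2^{-10},\qquad k=2/\eta=2^{11},\qquad \kappa=2^{23}r,\qquad b=\lfloor\eta M/\kappa\rfloor .
\]
The hypothesis on $M$ says that $\eta M\ge\kappa$. Therefore $b\ge1$ and
\begin{equation}\label{eq:b}
\eta M/2\le b\kappa\le\eta M .
\end{equation}
We have $u=re\kappa$. Arrange the $u$ variables in blocks $z_{s,v}\in(\F^*)^\kappa$, indexed by $s\in[r]$ and $v\in[e]$. Split an exponent $\beta\in\Z_M^u$ into blocks $\beta_{s,v}\in\Z_M^\kappa$ in the same way. The $e$ blocks with a given $s$ form \emph{round} $s$.

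Let $I\subseteq\Z_M$ consist of the residues of the integers in the open interval $(-\eta M,2\eta M)$. Since $\eta M\ge1$,
\begin{equation}\label{eq:I}
|I|\le3\eta M+1\le4\eta M=2^{-8}M .
\end{equation}

\subsubsection{Technical Lemmas}

We first choose the labels. Call $\alpha,\alpha'\in\{\pm1\}^\kappa$ \emph{nearly orthogonal} if $|\ip{\alpha,\alpha'}|\le\eta\kappa$ over the integers.

\begin{claim}[Labels]\label{cl:labels}
There are vectors $\alpha_{j,v}\in\{\pm1\}^\kappa$, for $j\in[g]$ and $v\in[e]$, with the following property. Whenever $j\ne j'$, the vectors $\alpha_{j,v}$ and $\alpha_{j',v}$ are nearly orthogonal for at least $e/2$ values of $v$. They can be found in $Lg\cdot\poly(u)$ operations.
\end{claim}
\begin{proof}
Say that two elements of $(\{\pm1\}^\kappa)^e$ \emph{conflict} if more than $e/2$ of their $e$ corresponding pairs of blocks fail to be nearly orthogonal. Every element conflicts with itself.

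Fix one element and choose another uniformly. The $e$ pairs fail independently. By Fact \ref{fact:hoeffding}, each fails with probability
\[
\rho\le2\exp(-\eta^2\kappa/2)=2\exp(-4r)\le2^{-2r-2}.
\]
The probability of a conflict is therefore at most $2^e\rho^{e/2}=(4\rho)^{e/2}\le2^{-re}$.

Scan the $2^{\kappa e}\le L$ elements, and keep each one that conflicts with none of those kept so far. A kept element excludes at most a $2^{-re}$ fraction of all the elements. So the scan finds $g<2^{re}$ of them, and we stop it at that point.
\end{proof}

The next claim is the steering step. For $\alpha\in\{\pm1\}^\kappa$ and $\gamma\in\Z_M^\kappa$, let $\theta\in\{0,\ldots,M-1\}$ represent the residue $\ip{\alpha,\gamma}$, and define
\[
i(\alpha,\gamma)=\lfloor\theta/(b\kappa)\rfloor .
\]
By \eqref{eq:b} we have $i(\alpha,\gamma)\in\{0,\ldots,k-1\}$. It matters that this choice does not depend on the second vector $\alpha'$ below.

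\begin{claim}[Steering]\label{cl:steer}
Let $i=i(\alpha,\gamma)$. For every $\alpha'$ that is nearly orthogonal to $\alpha$,
\[
\ip{\alpha,\ \gamma+ib(\alpha'-\alpha)}\in I .
\]
\end{claim}
\begin{proof}
Since $\ip{\alpha,\alpha}=\kappa$, this residue is represented by the integer
\[
(\theta-ib\kappa)+ib\ip{\alpha,\alpha'} .
\]
The first term lies in $[0,b\kappa)\subseteq[0,\eta M)$. The second has absolute value at most $\eta\cdot ib\kappa\le\eta\theta<\eta M$. The sum lies in $(-\eta M,2\eta M)$.
\end{proof}

For $j\in[g]$, let $V_j$ be the set of exponents $\beta\in\Z_M^u$ such that
\[
\ip{\alpha_{j,v},\beta_{s,v}}\in I\quad\text{for at least $re/4$ pairs }(s,v)\in[r]\times[e].
\]
This set will contain all the interference from column $j$. Define
\[
K=\Z_M^u\setminus\bigcup_{j\in[g]}V_j .
\]

\begin{claim}[Half of the Exponents are Clean]\label{cl:clean}
$|K|\ge L/2$.
\end{claim}
\begin{proof}
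Choose $\beta$ uniformly and fix $j$. The $re$ residues $\ip{\alpha_{j,v},\beta_{s,v}}$ depend on disjoint blocks of $\beta$, so they are independent. Each is uniform in $\Z_M$, because $\alpha_{j,v}$ has entries $\pm1$. By \eqref{eq:I} and a union bound over sets of pairs,
\[
\Pr[\beta\in V_j]\le2^{re}\cdot(2^{-8})^{re/4}=2^{-re}.
\]
There are $g=2^{re-1}$ values of $j$, so $\Pr[\beta\notin K]\le1/2$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:tile}}

\paragraph{The sketch} For a round $s\in[r]$, a tuple of scales $\bi=(i_1,\ldots,i_e)\in\{0,\ldots,k-1\}^e$ and a column $j\in[g]$, define the monomial
\[
\mu_{s,\bi,j}(z)=\prod_{v=1}^e z_{s,v}^{\,i_vb\,\alpha_{j,v}} .
\]
It involves only the variables of round $s$, and it never vanishes. The sketch has one coordinate for each pair $(s,\bi)$:
\[
h_z(x)_{s,\bi}=\sum_{j=1}^g x_j\,\mu_{s,\bi,j}(z).
\]
There are $rk^e=t$ coordinates. The sketch does not depend on $A$.

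\paragraph{The tables} For a matrix entry $(\beta,j)$ and a round $s$, choose the scales
\[
\bi(\beta,j,s)=\big(i(\alpha_{j,1},\beta_{s,1}),\ \ldots,\ i(\alpha_{j,e},\beta_{s,e})\big).
\]
For $y\in\F^t$, define
\begin{equation}\label{eq:table}
C_z(y)=\sum_{\beta\in K}\sum_{j=1}^gA_{\beta,j}\,z^\beta\cdot
\Maj\left(\frac{y_{1,\bi(\beta,j,1)}}{\mu_{1,\bi(\beta,j,1),j}(z)},\ \ldots,\ \frac{y_{r,\bi(\beta,j,r)}}{\mu_{r,\bi(\beta,j,r),j}(z)}\right).
\end{equation}

\paragraph{Correctness} Fix $x\in\{0,1\}^g$ and a matrix entry $(\beta,j)$. Substitute $y=h_z(x)$ in the corresponding term of \eqref{eq:table}, and view the result as a function of $z$. Write $\bi^s=(i^s_1,\ldots,i^s_e)$ for $\bi(\beta,j,s)$. The $s$-th argument of $\Maj$ becomes $x_j+E_s(z)$, where
\[
E_s(z)=\sum_{j'\ne j}x_{j'}\prod_{v=1}^e z_{s,v}^{\,i^s_vb\,(\alpha_{j',v}-\alpha_{j,v})} .
\]
Since $x_j\in\{0,1\}$, Fact \ref{fact:maj} gives
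\begin{equation}\label{eq:split}
z^\beta\,\Maj(x_j+E_1,\ldots,x_j+E_r)=x_jz^\beta+\sum_{|S|>r/2}c_{x_j,S}\;z^\beta\prod_{s\in S}E_s(z).
\end{equation}

\begin{claim}[Location of the Interference]\label{cl:interference}
If $|S|>r/2$, then $z^\beta\prod_{s\in S}E_s(z)$ is a linear combination of monomials $z^{\beta'}$ with $\beta'\in V_j$.
\end{claim}
\begin{proof}
Expand the product. A term of the expansion is obtained by choosing a column $j_s\ne j$ for each $s\in S$. Different rounds use different variables, so the exponent $\beta'$ of this term satisfies
\[
\beta'_{s,v}=\beta_{s,v}+i^s_vb\,(\alpha_{j_s,v}-\alpha_{j,v})\qquad\text{for all }s\in S,\ v\in[e].
\]
Fix $s\in S$. By Claim \ref{cl:labels}, there are at least $e/2$ values of $v$ for which $\alpha_{j_s,v}$ is nearly orthogonal to $\alpha_{j,v}$. For each of them we have $i^s_v=i(\alpha_{j,v},\beta_{s,v})$, so Claim \ref{cl:steer} gives $\langle\alpha_{j,v},\beta'_{s,v}\rangle\in I$. Over all $s\in S$ this produces at least $|S|e/2>re/4$ pairs $(s,v)$. Hence $\beta'\in V_j$.
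\end{proof}

Multiply \eqref{eq:split} by $A_{\beta,j}$ and sum over all entries. By Claim \ref{cl:interference},
\[
F_x(z)=\sum_{\beta\in K}(Ax)_\beta\,z^\beta+\big(\text{a linear combination of monomials $z^{\beta'}$ with $\beta'\notin K$}\big).
\]
The expansion in Fact \ref{fact:fourier} is unique, so $\widehat{F_x}(\beta)=(Ax)_\beta$ for every $\beta\in K$. Claim \ref{cl:clean} gives the size of $K$.

\paragraph{Running time} Claim \ref{cl:labels} constructs the labels. We list $K$ by testing each of the $L$ exponents against each of the $g$ sets $V_j$. A sketch consists of $t$ sums of $g$ monomials. Formula \eqref{eq:table} has at most $Lg$ terms, each of which takes $\poly(u,M)$ operations. This proves Theorem \ref{thm:tile}. \hfill$\Box$

\subsection{From Tiles to Matrices}\label{sec:assembly}

Fix $r,e,\F$ as in Theorem \ref{thm:tile}. Let $A\in\F^{m\times n}$, and suppose that $L\le m$. Pad $A$ with zeros and cut it into \emph{row groups} of $|K|$ rows and \emph{column groups} of $g$ columns. Identify the rows in each group with $K$. Write $A^{R,J}$ for the tile in row group $R$ and column group $J$, and $x^J$ for the part of $x$ in column group $J$.

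\begin{Procedure}
\emph{Preprocessing.} For each tile $A^{R,J}$, each $z\in(\F^*)^u$ and each $y\in\F^t$, store the value $C^{R,J}_z(y)$ given by \eqref{eq:table}.

\medskip
\emph{Query $x\in\{0,1\}^n$.}
\begin{enumerate}
\item For each $J$ and $z$, compute the sketch $h_z(x^J)$.
\item For each $R$ and $z$, compute $F^R(z)=\sum_JC^{R,J}_z\big(h_z(x^J)\big)$ by table lookups.
\item For each $R$, take the Fourier transform of $F^R$ and output its coefficients on $K$.
\end{enumerate}
\caption{Multiplication by a $0/1$ Vector over $\F$ \label{proc:main}}
\end{Procedure}

\begin{lemma}\label{lem:assembly}
Procedure \ref{proc:main} outputs $Ax$. It stores at most $3m\lceil n/g\rceil$ tables of $|\F|^t$ field elements each. A query makes one lookup in each table. Steps 1 and 3 together take $\big(\lceil n/g\rceil Lgt+m\big)\cdot\poly(u,M)$ operations, and they do not access the tables.
\end{lemma}
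\begin{proof}
By Theorem \ref{thm:tile} and the linearity of the Fourier transform, for $\beta\in K$ we have
\[
\widehat{F^R}(\beta)=\sum_J(A^{R,J}x^J)_\beta .
\]
This is the entry of $Ax$ in row $\beta$ of group $R$.

There are at most $2m/L+1\le3m/L$ row groups and $\lceil n/g\rceil$ column groups, and each tile has $L$ tables. This gives the number of tables and lookups. Step 1 computes $\lceil n/g\rceil L$ sketches. Step 3 computes at most $3m/L$ transforms, each at cost $O(uML)$.
\end{proof}

\begin{proofof}{Theorem \ref{thm:main}}
We may assume that $m$ is sufficiently large in terms of $\eps$ and $d$. Put $\lambda=\log m$.

\paragraph{Parameters} Let $P=\lceil(4d+4)\lambda\rceil$. We run Procedure \ref{proc:main} over $\F_p$ for every prime $p\in(P,2P]$, with
\[
e=\left\lfloor\frac{\log\lambda}{44}\right\rfloor,\qquad
r=\text{the largest odd integer that is at most }\frac{\sqrt{\eps\lambda}}{2^{11}\log\lambda}.
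\]
Then $M=p-1$ satisfies $2^{33}r\le\lambda\le M\le\lambda^2$, so Theorem \ref{thm:tile} applies. Its parameters satisfy
\begin{align*}
\log L&=2^{23}r^2e\log M\le2^{23}\cdot\frac{\eps\lambda}{2^{22}\log^2\lambda}\cdot\frac{\log\lambda}{44}\cdot2\log\lambda=\frac{\eps\lambda}{11},\\
t&=r\cdot2^{11e}\le\lambda^{1/2}\cdot\lambda^{1/4}=\lambda^{3/4},\\
\log g&=re-1=(1-o(1))\frac{\sqrt{\eps\lambda}}{44\cdot2^{11}}.
\end{align*}
Since $44\cdot2^{11}<2^{17}$, we have $2^{c\sqrt\lambda}\le g\le m^{o(1)}$. Also $L\le m^{\eps/11}$, so $Lg\le m$, and $u$, $M$ and $t$ are all $\polylog(m)$. A sketch occupies $t\lceil\log p\rceil=o(\log m)$ bits. It therefore fits in one word and indexes an array of length $m^{o(1)}$.

\paragraph{Preprocessing} Fix a prime $p$ and reduce $A$ modulo $p$. By Lemma \ref{lem:assembly} there are at most $3m\lceil n/g\rceil\cdot m^{o(1)}$ table entries. Each is computed in time $Lg\cdot\polylog(m)$. There are $O(\lambda)$ primes, so the total time and space are at most $mn\cdot L\cdot m^{o(1)}=O(m^{1+\eps}n)$.

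\paragraph{Queries} First let $x\in\{0,1\}^n$. By Lemma \ref{lem:assembly} and $Lg\le m$, we obtain $Ax$ modulo each prime in time $m\lceil n/g\rceil\cdot\polylog(m)$. The entries of $Ax$ have absolute value at most $nm^d\le m^{2d}$. By Fact \ref{fact:primes}, the product of the primes is at least $2^{P/2}\ge m^{2d+2}$. Chinese remaindering therefore recovers each entry of $Ax$ exactly, in time $\polylog(m)$.

A general vector can be written as $x=\sum_\ell2^\ell(x^{+,\ell}-x^{-,\ell})$ with $O(\log m)$ vectors $x^{\pm,\ell}\in\{0,1\}^n$. Multiply $A$ by each of them and combine the results. This costs one more logarithmic factor.
\end{proofof}

\begin{remark}
The saving is limited by the requirement $L\le m$ together with $\log L=\Theta(\log^2g)$. A version of Theorem \ref{thm:tile} with $L=\poly(g)$ and sketches of $O(\log g)$ bits would give truly subquadratic query time. We do not know whether one exists.
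\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Upper Bound for the Multiphase Problem}

\begin{theorem}\label{thm:multiphase}
For all constants $\eps\in(0,1]$ and $d\ge1$ there is $c'>0$ with the following property. Let $m^{1/d}\le n\le m^d$ and $1\le a\le c'\sqrt{\log m}$. For every integer $B\in[1,n]$, Problem \ref{prob:mp} has a deterministic word-RAM data structure with preprocessing time $O(m^{1+\eps}n)$ and worst-case bounds
\[
t_q=O(B),\qquad t_u=O\left(\frac{mn}{B\cdot2^{c'\sqrt{\log m}}}\right).
\]
\end{theorem}
\begin{proof}
Since $\psi$ is symmetric, it suffices to return the count $\sum_j\phi(S_q[j],T[j])$. Form a matrix $A$ whose rows are the queries $q$ and whose columns are the pairs $(j,\sigma)\in[n/a]\times\{0,1\}^a$, with entries $\phi(S_q[j],\sigma)$. Let $x(T)$ be the $0/1$ vector with a one at $(j,\sigma)$ exactly when $T[j]=\sigma$. The count for query $q$ is then $(A\,x(T))_q$.

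Apply Theorem \ref{thm:main} with $\eps/2$ and $\lceil d\rceil+1$, let $c$ be its constant, and put $c'=c/3$. The matrix has at most $n2^a$ columns, and $2^a\le2^{c'\sqrt{\log m}}=m^{o(1)}$. So the preprocessing time is as claimed. Because $n\ge m^{1/d}$, one product takes time
\[
\tau=O\big(mn/2^{c'\sqrt{\log m}}\big).
\]

Divide the updates into phases of $B$ updates each. Let $T^{(i)}$ be the value of $T$ at the end of phase $i$, with $T^{(-1)}=T^{(0)}=0^n$. We keep the current $T$ in an array. For each update we log the block index, the old value and the new value.

At the start of phase $i+1$ we hold the vector $A\,x(T^{(i-1)})$ and a private copy of $x(T^{(i-1)})$. For $i=0$ these are prepared during preprocessing. During the phase, a background job applies the log of phase $i$ to the private copy and computes $A\,x(T^{(i)})$ in a second buffer. The job takes $O(B+\tau)$ steps, which we spread evenly over the $B$ updates of the phase. At the end of the phase the two buffers exchange roles. An update thus costs $O(1+\tau/B)$, which is within the claimed bound since $B\le n$.

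A query $q$ in phase $i+1$ reads entry $q$ of $A\,x(T^{(i-1)})$. For each of the at most $2B$ later updates, say to block $j$, it adds $\phi(S_q[j],\text{new value})-\phi(S_q[j],\text{old value})$. The result is the current count.
\end{proof}

For $m=n$, the choice $B=\lceil n/2^{(c'/2)\sqrt{\log n}}\rceil$ makes both bounds $n/2^{\Omega(\sqrt{\log n})}$.

\subsection{Large Words}

With $w$-bit words, the method of the Four Russians and word packing save a factor of about $w^2$. In the cell-probe model the exponent $2$ can be replaced by any constant. For polynomially large words this is a polynomial improvement.

\begin{theorem}\label{thm:words}
For every $C\ge1$ there is $\alpha>0$ such that the following holds for all large $n$ and all $w$ with $4\log n\le w\le n^\alpha$. Problem \ref{prob:omv} for $n\times n$ matrices over $\F_2$ has a deterministic, non-adaptive cell-probe data structure with at most $2^w$ cells of $w$ bits and $O(n^2/w^C)$ probes per query.
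\end{theorem}
\begin{proof}
Fix an odd constant $r\ge44(C+1)$ and a constant-size field $\F$ of characteristic $2$ with $|\F|>2^{33}r$. Let $e=\lfloor(\log w)/44\rfloor$. For large $n$,
\[
g=2^{re-1}\ge2^{-r-1}w^{r/44}\ge w^C,\qquad t\le rw^{1/4},\qquad L=M^{2^{23}r^2e}\le w^{C'},
\]
where $C'$ depends only on $C$. Put $\alpha=1/C'$, so that $g\le L\le n$.

View $A$ as a matrix over $\F\supseteq\F_2$ and apply Procedure \ref{proc:main}, with one table entry per cell. The addresses depend only on $x$. By Lemma \ref{lem:assembly}, a query makes at most $3n\lceil n/g\rceil\le6n^2/w^C$ probes. The number of cells is at most $6n^2|\F|^t=6n^2\cdot2^{o(w)}\le2^w$.
\end{proof}

\subsection{Dynamic Linear Algebra and Nearest Neighbors}

The Sherman--Morrison formula handles a rank-one update to a matrix inverse in $O(n^2)$ operations. Faster algorithms are known for more restricted updates, such as changes to a single entry \cite{San04}. We save a super-polylogarithmic factor for general rank-one updates.

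\begin{corollary}
Let $p\le\poly(n)$ be prime, and let $X\in\F_p^{n\times n}$ undergo updates $X\gets X+yy'^{\top}$, with $y,y'\in\F_p^n$, that keep it invertible. After $O(n^3)$ preprocessing, a deterministic data structure maintains $\det X$ in amortized time $n^2/2^{\Omega(\sqrt{\log n})}$ per update. It returns $X^{-1}x$, for any given $x$, within the same bound in the worst case.
\end{corollary}
\begin{proof}
Store $X^{-1}$ as a matrix $N$ plus at most $R=\lceil\sqrt n\rceil$ rank-one terms. Preprocess $N$ and $N^\top$ by Theorem \ref{thm:main} with $\eps=1/4$. Multiplying a vector by $X^{-1}$ or by its transpose then takes time $n^2/2^{\Omega(\sqrt{\log n})}+O(nR)$.

For an update, compute $X^{-1}y$, $y'^\top X^{-1}$ and $\delta=1+y'^\top X^{-1}y$. The determinant is multiplied by $\delta$, and the inverse gains the rank-one term $-\delta^{-1}(X^{-1}y)(y'^\top X^{-1})$.

After $R$ updates, add the stored terms to $N$ and preprocess again. Their sum is a product of an $n\times R$ and an $R\times n$ matrix. Strassen's algorithm \cite{Str69}, applied to $R\times R$ blocks, computes it in time $O(n^2R^{0.81})$. The rebuilding cost per update is therefore $O(n^2R^{-0.19}+n^{2.25}/R)=n^{2-\Omega(1)}$.
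\end{proof}

Finally, in a wide range of dimensions an exact scan of a point set need not pay for the dimension.

\begin{corollary}
For every $\eps\in(0,1]$ there is $c>0$ such that $m$ points with $O(\log m)$-bit integer coordinates, in dimension $n\le2^{c\sqrt{\log m}}$, can be preprocessed in time $O(m^{1+\eps}n)$ with the following guarantee. The exact squared Euclidean distances from a query point with $O(\log m)$-bit integer coordinates to all $m$ points, and hence a nearest neighbor, are found in time $m\cdot\polylog(m)$.
\end{corollary}
\begin{proof}
Let the points be the rows $A_q$ of a matrix $A$, and store their squared norms. Use Theorem \ref{thm:main} and the identity $\|A_q-x\|^2=\|A_q\|^2-2(Ax)_q+\|x\|^2$.
\end{proof}

\end{document}
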